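# Level statistics and power spectrum of Hamiltonians with few random couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Hamiltonians $H=\sum_{\alpha=1}^m g_\alpha A_\alpha$, where the $A_\alpha$ are deterministic $N\times N$ matrices and the couplings $g_\alpha$ are independent Gaussians. Under mixing conditions on the $A_\alpha$, we prove that the unfolded bulk spectrum of a typical individual Hamiltonian converges to the ${\rm Sine}_2$ point process. Its frequency-averaged power spectrum converges to the Painlevé V law of the circular unitary ensemble. The number of couplings can be as small as $N^{\kappa}$, for any fixed $\kappa>0$. In particular, the results hold for $n$-qubit Hamiltonians made of $2^{\kappa n}$ random Pauli strings.

## 1. Introduction

### 1.1. Brief overview and motivation

Odlyzko [1] and Relaño et al. [2] proposed to read an ordered spectrum as a time series and to study its power spectrum. Building on Ref. [3], Riser and Kanzieper [4] found the limiting power spectrum of the circular unitary ensemble,
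$$
S_\infty(\omega)=\frac{1}{2\sin^2(\omega/2)}\,{\rm Re}\int_0^\infty \mathbb E\,e^{i\omega\mathcal N(\lambda)}\,d\lambda,\qquad 0<\omega<\pi . \tag{1.1}
$$
Here $\mathcal N(\lambda)$ counts the points of the unit-density ${\rm Sine}_2$ process in $[0,\lambda]$, and the integrand is expressed through a fifth Painlevé transcendent. Following the Bohigas–Giannoni–Schmit conjecture [5], this law is expected to describe chaotic quantum systems without time-reversal symmetry.

A physical Hamiltonian, however, has far fewer parameters than energy levels, while proofs of bulk universality use much more randomness. Wigner matrices [6] and their correlated generalizations [7] contain of order $N^2$ random variables. Even a random regular graph of fixed degree [8] involves of order $N$ random choices. One-parameter families are treated in Ref. [9], but there the fixed matrix is itself a typical Wigner matrix.

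For spin and fermion Hamiltonians with few couplings, the rigorous results known to us concern global quantities such as the density of states and the norm [10, 11, 12]. The closest is Ref. [12], which proves the semicircle law for sums of random Pauli strings.

This paper reaches the scale of individual levels when the number of couplings is an arbitrarily small power of the number of levels. We write $\langle X\rangle=N^{-1}{\rm tr}X$. The operator norm is $\|X\|$, and $\|X\|_s$ is the unnormalized Schatten norm.

**Definition 1.1.** Let $A_1,\dots,A_m$ be deterministic traceless Hermitian $N\times N$ matrices with $\sum_\alpha A_\alpha^2=1$. Let
$$
H=H(g)=\sum_{\alpha=1}^m g_\alpha A_\alpha ,
$$
where $g$ is a standard Gaussian vector. A sequence of such models, with $N\to\infty$, is called *mixing* if the following hold for some fixed $\delta>0$.

- **(H1)** $\|\sum_\alpha A_\alpha XA_\alpha\|_2\le N^{-\delta}\|X\|_2$ for every traceless $X$.
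- **(H2)** $\|\sum_\alpha A_\alpha\otimes A_\alpha\|\le N^{-\delta}$.
- **(H3)** For every fixed $l$, the product $X$ of $l$ independent copies of $H$ satisfies $\mathbb E\|\sum_\alpha A_\alpha XA_\alpha-\langle X\rangle\|\le C_lN^{-\delta}$. ■

Condition (H1) is a quantum expander property and excludes common conserved quantities. Condition (H2) excludes antiunitary symmetries. Condition (H3) is an operator-norm version of (H1), required only for products of bounded length.

**Definition 1.2.** Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$, and let $\mathsf F$ be the distribution function of the semicircle law on $[-2,2]$. The unfolded levels are $x_j=N\mathsf F(\lambda_j)$, with spacings $s_j=x_{j+1}-x_j$. Fix a compact interval $J\subset(0,1)$ of positive length and put $J_N=NJ$.

For a given $H$, let $\mathcal P_H$ be the law of $\sum_j\delta_{x_j-x}$ when $x$ is uniform on $J_N$. The *power spectrum of spacings* of $H$ is
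$$
S_H^{\rm sp}(\omega)=\frac1{|J_N|}\Big|\sum_{j:\,x_j\in J_N}(s_j-1)e^{i\omega j}\Big|^2 .\qquad ■
$$

### 1.2. Main results and discussion

**First (central) result.**—The local statistics of a typical individual Hamiltonian are universal.

**Theorem 1.3.** *For every mixing sequence, $\mathcal P_H$ converges weakly, in probability, to the law of the unit-density ${\rm Sine}_2$ process.*

**Second result.**—Its power spectrum follows the law (1.1).

**Theorem 1.4.** *For every mixing sequence and every continuous function $\phi$ on $[0,\pi]$,*
$$
\int_0^\pi \phi(\omega)\,S_H^{\rm sp}(\omega)\,d\omega\longrightarrow\int_0^\pi \phi(\omega)\,4\sin^2(\omega/2)\,S_\infty(\omega)\,d\omega\qquad\text{in }L^1(\mathbb P).
$$

The factor $4\sin^2(\omega/2)$ converts the power spectrum of levels into that of spacings.

**Third result.**—The hypotheses are easy to check for qubit Hamiltonians. Let $N=2^n$. A Pauli string is a tensor product of $n$ matrices from $\{1,\sigma^x,\sigma^y,\sigma^z\}$. Define signs by $PP'=\chi(P,P')P'P$ and $P^T=\epsilon(P)P$.

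**Corollary 1.5.** *Let $H=m^{-1/2}\sum_\alpha g_\alpha P_\alpha$, where $P_1,\dots,P_m$ are non-identity Pauli strings. The conclusions of Theorems 1.3 and 1.4 hold in each of the following cases.*

*(i) The strings are deterministic and, for some fixed $\kappa>0$,*
$$
\max_{P\ne1}\Big|\frac1m\sum_\alpha\chi(P_\alpha,P)\Big|+\max_P\Big|\frac1m\sum_\alpha\epsilon(P_\alpha)\chi(P_\alpha,P)\Big|\le N^{-\kappa}. \tag{1.2}
$$

*(ii) The strings are independent and uniform, and $m\ge N^\kappa$ for some fixed $\kappa>0$.*

**Remark 1.6.** In Corollary 1.5 the number of terms is still exponential in $n$, though with an arbitrarily small rate. Local spin chains, the Sachdev–Ye–Kitaev model and the regime $m={\rm poly}(n)$ are not covered. Theorem 1.3 averages over energy, and Theorem 1.4 averages over frequency. ■

**Method and relation to earlier work.**—We let the couplings perform Brownian motion and follow the resolvent along characteristics. This technique and its extension to products of resolvents come from Refs. [13, 14]. The role of crossing contractions in comparing a Gaussian matrix with a free model is familiar from Ref. [15]. We identify the limit through the loop-equation theorem of Bourgade and Huang [16].

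Two difficulties are specific to $m\ll N$.

- The spectrum moves collectively by many level spacings. We therefore follow a quantile of the spectrum instead of an energy, and recenter the $A_\alpha$ continuously.
- The covariance tensor of $H$ has rank at most $m$, so it is far from that of the Gaussian unitary ensemble (GUE). We show that the two become close after compression to a narrow spectral window. This leads to an infinite hierarchy of operator norms, which Lemma 3.3 closes.

Section 2 states the main estimate, Sections 3 and 4 prove it, and Section 5 deduces the theorems. Corollary 1.5 is proved in the Appendix.

## 2. Flow at a fixed quantile

### 2.1. Preliminaries

We may assume $\delta\le1$. After a rotation of $g$, we may also assume $m\le N^2$. Constants $c,C$ may depend on all fixed parameters.

We write $x\lesssim y$, or $x=\tilde O(y)$, if $|x|\le(\log N)^Cy$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$. We write $x\prec y$ if $|x|\le N^\varepsilon y$ w.o.p. for every $\varepsilon>0$.

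We use Hölder's inequality and Riesz–Thorin interpolation for Schatten norms,, and two standard facts about independent standard Gaussians $\xi_i$. The first is the matrix Khintchine inequality [17],
$$
\mathbb E\Big\|\sum_i\xi_iZ_i\Big\|^2\le C\log N\,\Big(\Big\|\sum_iZ_iZ_i^*\Big\|+\Big\|\sum_iZ_i^*Z_i\Big\|\Big). \tag{2.1}
$$
The second is that all $L^p$ norms, $1\le p<\infty$, of a Banach-valued Gaussian polynomial are comparable, with constants depending only on $p$ and the degree [18].

To represent the GUE, fix $N^2$ Hermitian matrices $B_\gamma$ with ${\rm tr}B_\gamma B_{\gamma'}=\delta_{\gamma\gamma'}/N$. Then $\sum_\gamma B_\gamma XB_\gamma=\langle X\rangle$ and $\sum_\gamma B_\gamma\otimes B_\gamma=\Pi/N$, where $\Pi$ exchanges the two tensor factors.

### 2.2. Characteristics

Fix $0<\theta\le\delta/2$, and let $\varphi$ lie in a fixed compact subset of $(0,\pi)$. For $0\le t\le1$ put
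$$
\psi=N^{-\theta},\qquad r_*=1-N^{\theta-1},\qquad \eta=2-t-r_*,\qquad M=N\eta\ge1/\psi .
$$
For $r\in[1/2,r_*]$ put $\mathsf m_r=re^{i\varphi}$ and $z_r=-1/\mathsf m_r-t\,\mathsf m_r$. Then
$$
{\rm Im}\,z_r\asymp2-t-r,\qquad |z_r-z_{r'}|\asymp|r-r'|. \tag{2.2}
$$
Let $G_r=(H(g)-\sigma-z_r)^{-1}$ and $G=G_{r_*}$. The real shift $\sigma=\sigma(t,g)$ is fixed by the quantile condition
$$
{\rm Im}\langle\log G\rangle=\varphi-\frac t2\,{\rm Im}\,\mathsf m_{r_*}^2 . \tag{2.3}
$$
As a function of $\sigma$, the left side increases from $0$ to $\pi$, with derivative $\rho={\rm Im}\langle G\rangle>0$. Hence $\sigma$ is well defined and smooth, and $\sigma(0,0)=0$.

Write $\partial_\alpha=\partial/\partial g_\alpha$, $\sigma_\alpha=\partial_\alpha\sigma$ and $\sigma_{\alpha\beta}=\partial_\alpha\partial_\beta\sigma$. Set
$$
\mathring A_\alpha=A_\alpha-\sigma_\alpha,\qquad \mathcal D(X)=\sum_\alpha\mathring A_\alpha X\mathring A_\alpha-\langle X\rangle,
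$$
$$
\mathcal L=\partial_t+\tfrac12\sum_\alpha\partial_\alpha^2,\qquad D_\alpha=\sqrt\eta\,\partial_\alpha .
$$
Differentiating the resolvent gives
$$
\partial_\alpha G_r=-G_r\mathring A_\alpha G_r,\qquad \mathcal LG_r=G_r\Sigma_rG_r,\qquad \Sigma_r=\mathcal D(G_r)+\langle G_r\rangle-\mathsf m_r+\mathcal L\sigma . \tag{2.4}
$$
Differentiating Eq. (2.3) gives, successively,
$$
{\rm Im}\langle G\mathring A_\alpha\rangle=0,\qquad \rho\,\sigma_{\alpha\beta}=-{\rm Im}\langle G\mathring A_\alpha G\mathring A_\beta\rangle, \tag{2.5}
$$
$$
\rho\,\mathcal L\sigma=-\tfrac12{\rm Im}\big[(\langle G\rangle-\mathsf m_{r_*})^2+\langle G\mathcal D(G)\rangle\big], \tag{2.6}
$$
$$
\rho\,\mathcal L\sigma_\alpha={\rm Im}\langle G\Sigma_{r_*}G\mathring A_\alpha\rangle+\sum_\beta\sigma_{\alpha\beta}\,{\rm Im}\langle G^2\mathring A_\beta\rangle . \tag{2.7}
$$
By Eq. (2.5), $\sigma_\alpha$ is the mean of $A_\alpha$ in a state. Therefore $\sum_\alpha\sigma_\alpha^2\le1$ and $\sum_\alpha\mathring A_\alpha^2\le4$.

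### 2.3. Control parameters and the main estimate

Let $r_j=1-2^j(1-r_*)$ for those $j\ge0$ with $r_j\ge1/2$. Define the weights
$$
w=1+\sum_j{\rm Im}\,G_{r_j},\qquad v=(\eta w)^{1/2}.
$$
Then $|G_r|\le C|G|\le Cw$. Indeed, an eigenvalue at distance $d\le1$ from $\sigma+z_{r_*}$ receives weight at least $c/d$ from an index $j$ with ${\rm Im}\,z_{r_j}\asymp d$.

From now on, $G',G''$ denote members of $\{G_r,G_r^*\}$. The symbols $X,X',X_i,\dots$ denote such resolvents divided by $w$. Thus $\|X\|\le C$ and $G'=\eta^{-1}vX'v$. Put
$$
\tau(Z)=M^{-1}{\rm tr}Z,\qquad |Z|_2=\tau(Z^*Z)^{1/2},\qquad a_\alpha=\eta^{-1/2}v\mathring A_\alpha v,\qquad e_\gamma=\eta^{-1/2}vB_\gamma v .
$$
The reference family satisfies
$$
\sum_\gamma e_\gamma Ze_\gamma=\tau(v^2Z)\,v^2,\qquad \sum_\gamma e_\gamma\otimes e_\gamma=M^{-1}(v^2\otimes v^2)\Pi . \tag{2.8}
$$
We measure the difference between the two covariances by
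$$
\mathcal T(Z)=\sum_\alpha a_\alpha Za_\alpha-\sum_\gamma e_\gamma Ze_\gamma=\eta^{-1}v\,\mathcal D(vZv)\,v,
$$
$$
T_+=\sum_\alpha a_\alpha\otimes a_\alpha-\sum_\gamma e_\gamma\otimes e_\gamma,\qquad T_-=\sum_\alpha a_\alpha\otimes\bar a_\alpha-\sum_\gamma e_\gamma\otimes\bar e_\gamma .
$$
Both $T_\pm$ are Hermitian, $\|T_+\|_2=\|T_-\|_2$, and $T_-$ is the matrix of $\mathcal T$.

**Definition 2.1.** A *probe* is a matrix $y=\sum_\alpha\xi_\alpha a_\alpha$ with auxiliary Gaussian coefficients. A *GUE probe* is $\tilde y=\sum_\gamma\xi_\gamma e_\gamma$.

A *word* is a product $U=X_0y_1X_1\cdots y_lX_l$ with $l\ge0$. Each letter $y_i$ is either an independent probe or one end of a *chord*. A chord joins two positions and stands for
$$
\sum_\alpha(\cdots a_\alpha\cdots a_\alpha\cdots)-\sum_\gamma(\cdots e_\gamma\cdots e_\gamma\cdots)=\mathbb E(\cdots y\cdots y\cdots)-\mathbb E(\cdots\tilde y\cdots\tilde y\cdots).
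$$
Using the right side, with fresh Gaussian variables, is called *randomizing* the chord. The *size* of a word is its number of probes plus its number of chords. ■

Notice that $\mathcal T(U)$ is $U$ enclosed in one more chord.

Fix $0<\varepsilon\le\theta/20$, and put $L=N^\varepsilon$ and $p=\lceil4/\varepsilon\rceil$. Then $L^{10}\psi\le N^{-\theta/2}$ and $N^{1/p}\le L^{1/4}$. Let $K$ be a large constant, chosen in Lemma 3.3. The control parameters are
$$
\nu=\sup_r|\langle G_r\rangle-\mathsf m_r|,\qquad q=\sup_{G',G''}|\langle G'\mathcal D(G'')\rangle|,\qquad Q=\sup_X|\mathcal T(X)|_2,
$$
$$
\Lambda=\max_\pm\|T_\pm\|_{2p},\qquad b=\Big(\frac{\|T_+\|_2}{M}\Big)^{1/2}+\frac1M,
$$
$$
\mu_k=\sup_{{\rm size}(U)=k}\mathbb E_\xi\|\mathcal T(U)\|,\qquad \mu=\max_{k\le K}\mu_k .
$$

**Proposition 2.2.** *Let $g(t)$ be a standard Brownian motion started at $0$. W.o.p., for all $t\le1$,*
$$
b\le L^2\psi,\qquad \nu,\,q,\,Q,\,\Lambda\le L^3\psi,\qquad \mu\le L^5\psi, \tag{2.9}
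$$
*and $|\sigma|\le L^5\psi$.*

### 2.4. Consequences of the bounds (2.9)

Both lemmas below are deterministic statements about a point $(t,g)$ at which (2.9) holds.

**Lemma 2.3.** *(i) The quantities $\|v\|$, $\tau(v^2)$, $\|\sum a_\alpha^2\|$ and $\tau(\sum a_\alpha^2)$ are $\lesssim1$. So are all moments of $\|y\|$ and $|y|_2$.*

*(ii) $\sum_\alpha|\tau(a_\alpha Z)|^2\lesssim b^2|Z|_2^2$. Equivalently, $|\sum_\alpha u_\alpha a_\alpha|_2\lesssim b|u|$ for every vector $u$. Statements (i) and (ii) also hold for $e_\gamma$ and $\tilde y$.*

*(iii) $\sum_\alpha|{\rm tr}(a_\alpha Z)|^2\lesssim L^3\psi\,\|Z\|_1^2$.*

*(iv) If $\|Z\|,\|Z'\|\lesssim1$, then*
$$
\sum_{\alpha,\beta}|\tau(Za_\alpha Z'a_\beta)|^2\lesssim\psi^2,\qquad \sum_\alpha|\mathcal T(Za_\alpha Z')|_2^2\lesssim b^{2/p}\Lambda^2 .
$$

*(v) $|\mathcal L\sigma|+|v\Sigma_rv|_2\lesssim L^3\psi$, $\ \|v\Sigma_rv\|\lesssim L^5\psi$, and $\|\nabla^2\sigma\|_2+\sqrt\eta\,|\mathcal L\nabla\sigma|\lesssim\psi$.*

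*Proof.* (i) Use $\tau(v^2)=\langle w\rangle$ and $\sum a_\alpha^2=v(\langle w\rangle+\mathcal D(w))v$, the bounds on $\nu,Q,\mu_0$, and Eq. (2.1).

(ii), (iii) By Eq. (2.8),
$$
\sum_\alpha|{\rm tr}(a_\alpha Z)|^2={\rm tr}\big[T_+(Z\otimes Z^*)\big]+M^{-1}\|vZv\|_2^2 .
$$
Bound the first term by $\|T_+\|_2\|Z\|_2^2$ for (ii), and by $\|T_+\|\|Z\|_1^2$ for (iii).

(iv) Let $S=\sum a_\alpha\otimes\bar a_\alpha$. The first sum equals $M^{-2}{\rm tr}[(Z\otimes\bar Z)S(Z'\otimes\bar Z')S]$, and $\|S\|_2\lesssim Mb^2+1\lesssim M\psi$.

For the second sum, regard $Z_\alpha=Za_\alpha Z'$ as vectors and let $\varrho=M^{-1}\sum_\alpha|Z_\alpha\rangle\langle Z_\alpha|$. By (i) and (ii), ${\rm tr}\varrho\lesssim1$ and $\|\varrho\|\lesssim b^2$. The sum therefore equals
$$
{\rm tr}(T_-^2\varrho)\le\Lambda^2\|\varrho\|_{p/(p-1)}\lesssim\Lambda^2b^{2/p}.
$$

(v) Since $\rho\asymp1$, Eq. (2.6) gives $|\mathcal L\sigma|\le C(\nu^2+q)$. The bounds on $\Sigma_r$ then follow from $v\mathcal D(G_r)v=\mathcal T(X)$. Next, Eq. (2.5) reads $\rho\sigma_{\alpha\beta}=-{\rm Im}\,\tau(Xa_\alpha Xa_\beta)$, so (iv) bounds the Hessian. Finally, Eq. (2.7) and (ii) give $\sqrt\eta\,|\mathcal L\nabla\sigma|\lesssim bL^3\psi\le\psi$. □

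Terms in which a derivative falls on a factor $\mathring A_\alpha$ will be called *centering terms*. When $\eta\mathcal L$ or $\sum_\beta\xi'_\beta D_\beta$ acts on the factor $\mathring A_\alpha$ inside a probe, it replaces that probe by $v^2$ times a scalar. By Lemma 2.3(v), every $L^s$ norm of this scalar is $\lesssim\psi$.

**Lemma 2.4.** *Let $Y=v^2X'X''$, so that $vYv=\eta^2G'G''$. Then*
$$
|\mathcal T(Y)|_2\lesssim Q+N^{-1},\qquad |\tau(Y\mathcal T(X))|\lesssim q+N^{-1},\qquad \eta\langle G_r^2\rangle=O(\eta)+\tilde O(\nu+N^{-1}).
$$

*Proof.* If the two spectral parameters lie in opposite half-planes, use the resolvent identity. Otherwise, Eq. (2.2) shows that $G'G''$ is an average, with bounded weights, of $\partial_rG_r$ or of its adjoint.

Let $f(r)$ be any of $v\mathcal D(G_r)v$, $\langle G_r\mathcal D(G')\rangle$ and $\langle G_r\rangle-\mathsf m_r$. This function is analytic and bounded by $N^C$ within distance $c\eta$ of $[1/2,r_*]$. On a subinterval of length $c'\eta$, replace $f$ by its Taylor polynomial of degree $\lceil\log^2N\rceil$. Markov's inequality for the derivative of a polynomial then gives $\eta\|f'\|\lesssim\sup_r\|f\|+N^{-1}$. □

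## 3. Long words and transport of norms

### 3.1. Closing the hierarchy

We continue to assume (2.9). Expectations in this subsection are over auxiliary Gaussians only.

**Lemma 3.1.** *For fixed matrices $Z,Z'$, we have $\mathbb E\|\mathcal T(Z\tilde yZ')\|\lesssim b\|Z\|\|Z'\|$.*

*Proof.* Take $Z,Z'$ to be contractions and put $Z_\gamma=\sum_\alpha a_\alpha Ze_\gamma Z'a_\alpha$. By Eq. (2.8),
$$
\sum_\gamma Z_\gamma Z_\gamma^*=\sum_{\alpha,\beta}\tau(vZ'a_\alpha a_\beta Z'^*v)\;a_\alpha Zv^2Z^*a_\beta .
$$
The matrix of coefficients is positive semidefinite, with norm $\lesssim b^2$ by Lemma 2.3(ii). Hence the sum has norm $\lesssim b^2$. The same argument applies to $\sum Z_\gamma^*Z_\gamma$ and to the GUE part of $\mathcal T$. Now use Eq. (2.1). □

We say that $\ell$ chords form a *ladder* if all their left ends precede all their right ends, and the right ends occur in the same order as the left ends or in the reverse order.

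**Lemma 3.2.** *A product of fixed contractions and a ladder of $\ell$ chords has norm at most $N^4\Lambda^\ell$.*

*Proof.* Tensor the segment spanned by the left ends with the segment spanned by the right ends. In the reverse case, transpose the second segment first. The result is a product of contractions and $\ell$ copies of $T_+$, respectively $T_-$. Each of its $N^4$ entries is at most $\Lambda^\ell$ in modulus. □

**Lemma 3.3.** *If $K=K(\theta,p)$ is large enough, then $\mu_K\lesssim L^3\psi$.*

*Proof.* Let $U$ have size $K$. There are three cases.

(i) *Two chords of $U$ span disjoint intervals.* We may take both to be minimal, meaning that no other chord has both ends inside either of them. Randomize all other chords.

Each selected chord now has the form $\mathcal T(U')$, where the letters of $U'$ are at most $K$ independent probes or GUE probes. By the definition of $\mu$ and Lemma 3.1, every $L^s$ norm of $\|\mathcal T(U')\|$ is $\lesssim\mu+b$. Hölder's inequality gives
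$$
\mathbb E\|\mathcal T(U)\|\lesssim(\mu+b)^2\lesssim\psi .
$$

(ii) *There are at least $K/2$ chords, and their intervals intersect pairwise.* These intervals have a common point, so all left ends precede all right ends. By the Erdős–Szekeres theorem, at least $\sqrt{K/2}$ of the chords form a ladder. Randomize the others and apply Lemma 3.2. Since $\Lambda\le N^{-\theta/2}$, the result is $\lesssim N^{-1}$ for large $K$.

(iii) *There are $l\ge K/2$ probes.* Randomize the chords of $U$ and condition on their variables. It then suffices to treat $U=Z_0y_1Z_1\cdots y_lZ_l$ with fixed contractions $Z_i$. Put $\Phi={\rm tr}\,|\mathcal T(U)|^{2p}$. Let $\mathbb E_i$ average the $i$-th letter as a probe, and let $\tilde{\mathbb E}_i$ average it as a GUE probe.

Each letter occurs $2p$ times in $\Phi$. Expand $\mathbb E_i-\tilde{\mathbb E}_i$ by Wick's formula, and telescope each difference of products of $p$ covariances. In every resulting term, one pair of occurrences carries a chord and the other pairs carry ordinary covariances.

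A term of $\prod_i(\mathbb E_i-\tilde{\mathbb E}_i)\Phi$ thus contains $l$ such chords. At least $l/2p^2$ of them join the same two of the $2p$ factors of $\Phi$, and these form a ladder. Representing all other pairs by fresh Gaussian variables, we obtain from Lemma 3.2
$$
\Big|\prod_i(\mathbb E_i-\tilde{\mathbb E}_i)\,\Phi\Big|\lesssim N^5\Lambda^{K/4p^2}\le N^{-2p}.
$$
Now multiply out the product on the left. Every term other than $\prod_i\mathbb E_i\Phi$ contains a GUE probe, and is $\lesssim Nb^{2p}$ by Lemma 3.1. Hence $\mathbb E\|\mathcal T(U)\|\lesssim N^{1/2p}b+N^{-1}\lesssim L^3\psi$. □

### 3.2. Two stochastic estimates

**Lemma 3.4.** *Fix an integer $k\ge1$. Let $\Gamma=x^{2k}\ge0$ be a smooth function of $(t,g)$, and let $h(t)>0$ be deterministic, smooth and nondecreasing. Suppose that $x\lesssim h$ at $t=0$ and that, up to a stopping time,*
$$
\eta\mathcal L\Gamma\le C\eta\,\Gamma+\tilde O\big(N^{-c}x^{2k}+hx^{2k-1}+h^2x^{2k-2}\big),\qquad \sum_\alpha|D_\alpha\Gamma|^2\lesssim N^{-c}x^{4k}+h^2x^{4k-2}.
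$$
*Then w.o.p. $x\lesssim h$ up to that time.*

*Proof.* Put $\Gamma_0=((\log N)^{C'}h)^{2k}$ with $C'$ large. By Young's inequality, $\log(1+\Gamma/\Gamma_0)$ has drift at most $C+\eta^{-1}\log^{-4}N$. Its quadratic variation has rate at most $\eta^{-1}\log^{-4}N$. Since $\int_0^1dt/\eta\le C\log N$, the exponential martingale inequality shows that it stays bounded with probability $1-e^{-c\log^3N}$. □

In particular, the lemma applies to $\Gamma=|u|^2$ when a vector $u$ starts at $0$ and satisfies $\eta\mathcal Lu=O(\eta)u+\tilde O(h)$ and $\sum_\alpha|D_\alpha u|^2\lesssim h^2$.

Next let $W$ be one of $w$, $w\otimes w$ and $w\otimes\bar w$. For a matrix $F$ on the same space put
$$
\hat F=\eta\,W^{1/2}FW^{1/2}.
$$
Both $vFv$ and $T_\pm$ have this form. Let $[Z]_i$ denote $Z$ acting on the $i$-th tensor factor, complex conjugated if that factor carries $\bar w$.

We allow $F(t,g)$ to depend polynomially on auxiliary Gaussians. In that case $\|F\|_{2k}^{2k}$ means $\mathbb E_\xi{\rm tr}|F|^{2k}$. A *GUE contraction* is an expression
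$$
\mathcal R=\sum_\gamma\mathbb E_\xi\,{\rm tr}\big(F_{(j)}\,[X'e_\gamma X']_i\,F_{(2k-j)}\,[X''e_\gamma X'']_{i'}\big),\qquad 0\le j\le k. \tag{3.1}
$$
Here $F_{(j)}F_{(2k-j)}$ is $(\hat F\hat F^*)^k$ or $(\hat F^*\hat F)^k$, cut after $j$ factors. When $j=0$ we require $i\ne i'$, so this case does not occur for $W=w$.

**Lemma 3.5.** *Put $x=\|\hat F\|_{2k}$. Let $h>0$ be deterministic and smooth, with $h/\eta$ nondecreasing and $x\lesssim h$ at $t=0$. Suppose that, up to a stopping time, (2.9) holds,*
$$
\|\widehat{\eta\mathcal LF}\|_{2k}+\Big\|\sum_\alpha\xi'_\alpha\widehat{D_\alpha F}\Big\|_{2k}\lesssim h \tag{3.2}
$$
*for a fresh Gaussian vector $\xi'$, and every GUE contraction satisfies*
$$
|\mathcal R|\lesssim N^{-c}x^{2k}+hx^{2k-1}+h^2x^{2k-2}. \tag{3.3}
$$
*Then w.o.p. $x\lesssim h$ up to that time.*

*Proof.* We apply Lemma 3.4, with $h/\eta$ in place of $h$, to
$$
\Gamma=\mathbb E_\xi{\rm tr}(WFWF^*)^k=(x/\eta)^{2k}.
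$$
The common powers of $\eta$ are omitted below. By Eq. (2.4),
$$
w^{-1/2}(D_\alpha w)w^{-1/2}=-\sum_j{\rm Im}(X_ja_\alpha X_j),\qquad X_j=G_{r_j}/w .
$$
There are four kinds of terms.

(i) *The generator acts on one factor $w$.* This contributes $\lesssim\sup_r\|v\Sigma_rv\|\,x^{2k}\lesssim N^{-c}x^{2k}$.

(ii) *Two distinct factors $w$ are differentiated.* We obtain $O(\log^2N)$ expressions (3.1) with $a_\alpha$ in place of $e_\gamma$. Each is a GUE contraction plus the same expression with a chord. For $j=0$, the chord term is $\lesssim\Lambda x^{2k}$.

For $j\ge1$, consider the map
$$
Z\longmapsto\sum_\alpha[a_\alpha]_iZ[a_\alpha]_{i'}-\sum_\gamma[e_\gamma]_iZ[e_\gamma]_{i'}.
$$
It acts on one row index and one column index of $Z$ as $T_+$, $T_-$ or a complex conjugate of these. Its norm for $\|\cdot\|_2$ is therefore at most $\Lambda$. Randomizing the chord shows that its norm for $\|\cdot\|_1$ is $\lesssim1$. By interpolation, its norm for $\|\cdot\|_{2k/(2k-j)}$ is $\lesssim\Lambda^{j/k}$. Hölder's inequality bounds the chord term by $\tilde O(\Lambda^{1/k}x^{2k})$.

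(iii) *A derivative acts on $F$ or $F^*$.* Write each sum over $\alpha$ as an expectation over $\xi'$. Hölder's inequality and Eq. (3.2) give $\tilde O(hx^{2k-1}+h^2x^{2k-2})$.

(iv) *Quadratic variation.* Differentiating one $w$ gives ${\rm tr}(a_\alpha Z)$ with $\|Z\|_1\lesssim x^{2k}$, so Lemma 2.3(iii) applies. Differentiating $F$ contributes $\lesssim h^2x^{4k-2}$, again by Hölder's inequality. □

## 4. Proof of Proposition 2.2

### 4.1. Initial values

At $t=0$ all resolvents are scalars, $\nabla\sigma=0$ and $\mathcal D(1)=0$. Thus $\nu=q=Q=0$. Conditions (H1) and (H2) give $\|T_\pm\|\lesssim N^{-\delta}\le\psi^2$. Hence $b\lesssim\psi$ and $\Lambda\lesssim N^{1/p}\psi$.

Lemma 2.3(i), (ii) and Lemma 3.1 hold at $t=0$ without any assumption on $\mu$. To bound $\mathcal T(U)$, select a minimal chord, possibly the outer one, and randomize the rest. Then (H3) or Lemma 3.1 applies to the selected chord. This gives $\mu\lesssim\psi$.

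Stop the process when one of the inequalities (2.9) first becomes an equality. We show that, w.o.p., each of them holds up to that time with an extra factor $N^{-c}$. By continuity, the process is then not stopped.

Two conventions are used throughout. When an estimate from an earlier step is needed, we also stop at its first failure. Suprema over the parameters $r$ are handled by a union bound on a grid of polynomial size, since all quantities are $N^C$-Lipschitz in them. As before, $Y=v^2X'X''$.

### 4.2. Traces and Hilbert–Schmidt norms

**(i) Traces of the recentered matrices.** We first prove
$$
\sum_\alpha|\tau(Ya_\alpha)|^2\lesssim\psi^2 . \tag{4.1}
$$
Notice that $\tau(Ya_\alpha)=\sqrt\eta\,\langle G'G''\mathring A_\alpha\rangle$. Start with $u_\alpha=\langle G_r^2\mathring A_\alpha\rangle$, which vanishes at $t=0$. Lemma 2.3(iv) and (v) give $\eta\sum_{\alpha,\beta}|D_\beta u_\alpha|^2\lesssim\psi^2$. For the drift we use
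$$
\mathcal L(G_r^2)=G_r^2\Sigma_rG_r+G_r\Sigma_rG_r^2+G_r\mathcal D(G_r^2)G_r+\langle G_r^2\rangle G_r^2 .
$$
By Lemmas 2.3 and 2.4,
$$
\eta^{3/2}\mathcal Lu_\alpha=O(\eta)\sqrt\eta\,u_\alpha+\tau(Za_\alpha)+\text{centering terms},\qquad |Z|_2\lesssim L^3\psi .
$$
The second term has Euclidean norm $\lesssim bL^3\psi\le\psi$. The centering terms have Euclidean norm $\lesssim\psi$ by Lemma 2.3(ii) and (v). Lemma 3.4 with $h=\psi/\sqrt\eta$ gives $\sqrt\eta\,|u|\lesssim\psi$.

Averaging over $r$ proves Eq. (4.1) for two resolvents in the same half-plane. For opposite half-planes, write
$$
(z_r-\bar z_{r'})G_rG_{r'}^*=(z_r-z_{r_*})G_rG+2i\,{\rm Im}\,G+(\bar z_{r_*}-\bar z_{r'})G^*G_{r'}^* .
$$
The middle term does not contribute, by Eq. (2.5). The other two coefficients are $O(|z_r-\bar z_{r'}|)$. This proves Eq. (4.1).

**(ii) The parameter $b$.** Apply Lemma 3.5 with $k=1$, $\hat F=T_+$ and $h=ML^3\psi^2$. Here $F=\sum\mathring A_\alpha\otimes\mathring A_\alpha-\Pi/N$. Put $b_\alpha=v^2\otimes a_\alpha+a_\alpha\otimes v^2$. Then
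$$
\widehat{D_\beta F}=-\sum_\alpha\sigma_{\alpha\beta}\,b_\alpha,\qquad \widehat{\eta\mathcal LF}=-\sqrt\eta\sum_\alpha(\mathcal L\sigma_\alpha)\,b_\alpha+\|\nabla^2\sigma\|_2^2\;v^2\otimes v^2 . \tag{4.2}
$$
By Lemma 2.3(ii) and (v), the left side of Eq. (3.2) is $\lesssim M(b\psi+\psi^2)\lesssim h$.

Equation (2.8) evaluates the three types of GUE contraction.

- For $j=0$, we have $|\mathcal R|\lesssim x^2/M$.
- For $j=1$ and $i\ne i'$, we have $\mathcal R=\tau(\mathcal T(Y)^2)$. By Lemma 2.4 this is $\lesssim L^6\psi^2\le h^2$.
- For $j=1$ and $i=i'$, we have $\mathcal R=M^2\tau(Z^2)$, where $Z=\sum_\alpha\tau(Ya_\alpha)a_\alpha-M^{-2}v^2Yv^2$. By Eq. (4.1), $|Z|_2\lesssim b\psi+\psi^2$, so $|\mathcal R|\lesssim h^2$.

Thus $\|T_+\|_2\lesssim ML^3\psi^2$, which gives $b\lesssim L^{3/2}\psi$.

**(iii) The parameter $q$.** Put
$$
\psi_1=\psi+(L^2\psi)^{1/p}L^3\psi\le N^{-c}L^3\psi .
$$
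Let $u=\langle G'\mathcal D(G'')\rangle=\tau(X'\mathcal T(X''))$, which is symmetric in the two resolvents.

A first derivative of a resolvent gives $\tau(X'a_\alpha X'\mathcal T(X''))$, of Euclidean norm $\lesssim bQ\le\psi$. The generator acting on one resolvent gives a term $\lesssim L^3\psi\,Q\le\psi$. Differentiating both resolvents gives
$$
\sum_\alpha\tau\big(X'a_\alpha X'\,\mathcal T(X''a_\alpha X'')\big)\lesssim b^{1/p}\Lambda\le\psi_1,
$$
by the Cauchy–Schwarz inequality and Lemma 2.3(iv). The centering terms are $\lesssim\psi$. Lemma 3.4 gives $q\lesssim\psi_1$.

**(iv) The parameter $Q$.** Apply Lemma 3.5 with $k=1$, $F=\mathcal D(G_r)$ and $h=\sqrt M\,\psi_1$. Up to centering terms,
$$
\widehat{D_\alpha F}=-\mathcal T(Xa_\alpha X),\qquad \widehat{\eta\mathcal LF}=\mathcal T(Xv\Sigma_rvX).
$$
Hence Eq. (3.2) follows from Lemma 2.3(iv), (v) and $\Lambda L^3\psi\le\psi$. The GUE contractions equal $M\,\tau(Y\hat F)\,\tau(Y\hat F^*)$. They are $\lesssim h^2$ by Lemma 2.4 and step (iii). Thus $Q\lesssim\psi_1$.

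**(v) The parameter $\nu$.** For $u=\langle G_r\rangle-\mathsf m_r$ we have
$$
D_\alpha u=-\tau(Ya_\alpha),\qquad \eta\mathcal Lu=\tau(Y\mathcal T(X))+\eta\langle G_r^2\rangle(u+\mathcal L\sigma)=O(\eta)u+\tilde O(\psi_1).
$$
Here we used Lemma 2.4, Eq. (2.6) and step (iii). Equation (4.1) and Lemma 3.4 give $\nu\lesssim\psi_1$.

### 4.3. Operator norms

**(vi) The parameter $\Lambda$.** Apply Lemma 3.5 with $k=p$, $\hat F=T\in\{T_+,T_-\}$ and $h=\psi_1+L^{11/4}\psi$. By Eq. (4.2) and its analogue for $T_-$, the left side of Eq. (3.2) is $\lesssim N^{1/p}\psi\le h$. It remains to check Eq. (3.3).

*The case $j=0$.* For $T_+$ we have $|\mathcal R|\lesssim x^{2p}/M$. For $T_-$ we have
$$
|\mathcal R|=|\tau(Y\mathcal T^{2p}(Y))|\le|\mathcal T(Y)|_2^2\,x^{2p-2}\lesssim\psi_1^2x^{2p-2},
$$
by Lemma 2.4 and step (iv).

*The case $j\ge1$, $T=T_-$, $i\ne i'$.* The map $Z\mapsto N\sum_\gamma[B_\gamma]_iZ[B_\gamma]_{i'}$ only rearranges the entries of $Z$. Since $j\le p$, this gives
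$$
|\mathcal R|\lesssim M^{-1}\|T^j\|_2\|T^{2p-j}\|_2\le b^2x^{2p-1}.
$$

*The remaining cases.* Put $\mathsf E(Z)=M^{-1}{\rm tr}_i(Z[Y]_i)$, where ${\rm tr}_i$ is the partial trace. For $i=i'$, Eq. (2.8) gives
$$
\mathcal R=M\,{\rm tr}\big[\mathsf E(TZ_1)\,\mathsf E(Z_2)\big],\qquad Z_1=T^{j-1},\quad Z_2=T^{2p-j}.
$$
For $T=T_+$ and $i\ne i'$, the same formula holds with $Z_1$ and $Z_2$ multiplied by $\Pi$, which commutes with $T_+$.

Since $\|Y\|\lesssim1$ and $\|Y\|_1\lesssim M$, interpolation gives $\|\mathsf E(Z)\|_s\lesssim M^{-1/s}\|Z\|_s$ for all $s\in[1,\infty]$.

Lemma 2.3(i) and (ii) bound the norm of $\sum_{\alpha,\beta}{\rm tr}(a_\alpha a_\beta)a_\alpha a_\beta$ by $\tilde O(Mb^2)$, and likewise for $e_\gamma$. Hence $\|{\rm tr}_iT^2\|\lesssim Mb^2$. The Cauchy–Schwarz inequality for the partial trace now gives the first of the two bounds
$$
\|\mathsf E(TZ)\|\lesssim b\|Z\|,\qquad \|\mathsf E(TZ)\|_1\lesssim M^{-1}\Lambda\|Z\|_1 .
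$$
Interpolating at $s=(2p-1)/(j-1)\in(2,\infty]$, we get $\|\mathsf E(TZ)\|_s\lesssim M^{-1/s}L^{5/2}\psi\,\|Z\|_s$. Therefore
$$
|\mathcal R|\lesssim L^{5/2}\psi\,{\rm tr}|T|^{2p-1}\le N^{1/p}L^{5/2}\psi\,x^{2p-1}\le hx^{2p-1}.
$$
We conclude that $\Lambda\lesssim\psi_1+L^{11/4}\psi$.

**(vii) The parameter $\mu$.** Put $k=\lceil K/\varepsilon\rceil$ and $h_d=N^{(K-d)/k}L^3\psi$. We prove $\mu_d\lesssim h_d$ by downward induction on $d$. The case $d=K$ is Lemma 3.3.

Let $U$ have size $d<K$ and $l$ letters. Then $\mathcal T(U)=\eta^{l/2}\hat F$, where $F$ is $\mathcal D$ applied to the corresponding product of the matrices $G'$, $\mathring A_\alpha$ and $B_\gamma$. We apply Lemma 3.5 with $h=\eta^{-l/2}h_d$, omitting the common power of $\eta$.

By Eq. (2.4), the derivatives in Eq. (3.2) produce four types of terms.

- Terms $\mathcal T(U')$, where $U'$ has one more probe or one more chord. Their norms are $\lesssim h_{d+1}$ by induction.
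- Terms containing the scalar part of $\Sigma_r$. These are $\lesssim L^3\psi$.
- Centering terms. These are $\lesssim\psi$.
- The GUE part of a term in which two distinct resolvents are differentiated.

In the last type, Eq. (2.8) replaces the segment $Z$ between the two insertions by $\tau(v^2Z)v^2$. This segment contains at least one letter.

Suppose first that $Z$ contains a probe, or exactly one end of some chord. Randomize all chords. Conditionally on the other letters, $\tau(v^2Z)$ is then Gaussian, and every $L^s$ norm of it is $\lesssim b$ by Lemma 2.3(ii).

Otherwise $Z$ contains a complete chord. After randomizing the other chords, it contains a factor $\mathcal T(Z')$, and in every $L^s$ norm
$$
|\mathcal T(Z')|_2\lesssim\Lambda+Q . \tag{4.3}
$$
Indeed, either $Z'$ is a single factor $X$, or it contains a letter and $|Z'|_2\lesssim1$. In both situations Hölder's inequality bounds the term by $\tilde O(L^3\psi)$. Passing from the operator norm to $\|\cdot\|_{2k}$ costs $N^{1/2k}$, so Eq. (3.2) holds.

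The GUE contractions are $M^{-1}\mathbb E_\xi[{\rm tr}(YF_{(j)})\,{\rm tr}(YF_{(2k-j)})]$. For $j=1$ they are $\lesssim\mathbb E_\xi[\,|\hat F|_2\,{\rm tr}|\hat F|^{2k-1}]$. For $j\ge2$, log-convexity of $s\mapsto{\rm tr}|\hat F|^s$ shows that they are $\lesssim\mathbb E_\xi[\,|\hat F|_2^2\,{\rm tr}|\hat F|^{2k-2}]$. The bound (4.3) applies to $\mathcal T(U)$ itself, so Eq. (3.3) follows from Hölder's inequality.

This completes the induction and gives $\mu\lesssim h_0\le L^4\psi$. All the bounds (2.9) have now been improved.

Finally, Lemmas 2.3(v) and 3.4 give first $|\nabla\sigma|\lesssim\psi$ and then $|\sigma|\lesssim L^3\psi$. □

## 5. Level statistics and power spectrum

### 5.1. Local law

Set $t=1$, so that $H$ has the law of Definition 1.1 and $M=1/\psi$. Write $R(z)=(H-z)^{-1}$, $z_*=\sigma+z_{r_*}$ and $E_\varphi={\rm Re}\,z_*$. Since $\varepsilon$ was arbitrary, Proposition 2.2 gives
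$$
\nu+q+\mu_0+\|T_+\|_2+|E_\varphi+2\cos\varphi|\prec M^{-1}. \tag{5.1}
$$

Equation (2.3) forces $|\sigma|\le\|H\|+C$. Hence all quantities below, together with their derivatives in $g$ and $\varphi$, are bounded by $(N+|g|)^C$. It follows that Eq. (5.1) holds simultaneously in $\varphi$, and that exceptional events are negligible in expectations. Differentiating Eq. (2.3) in $\varphi$ also gives
$$
|\partial_\varphi E_\varphi-2\sin\varphi|\prec M^{-1}. \tag{5.2}
$$

Thus, w.o.p., every energy in a compact subset of $(-2,2)$ equals some $E_\varphi$. Since $\langle|G|\rangle\lesssim1$ and $\theta$ can be arbitrarily small,
$$
\langle|R(z)|\rangle\prec1,\qquad \|R(z)\|_2\prec N, \tag{5.3}
$$
uniformly for ${\rm Re}\,z$ in that set and $|{\rm Im}\,z|\ge c/N$.

If $d\le d'$ and no eigenvalue lies within $d'$ of $E$, then
$$
{\rm Im}\langle R(E+id)\rangle\le\frac{2d}{d'}\,{\rm Im}\langle R(E+id')\rangle . \tag{5.4}
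$$
Comparing this with the bound on $\nu$ for the exponents $\theta$ and $2\theta$, we see that all unfolded bulk spacings are $\prec1$.

### 5.2. Loop equations

For a finite random configuration $\{\chi_i\}\subset\mathbb R$ and a real random variable $f_0$, put $f(\zeta)=f_0+\sum_i(\chi_i-\zeta)^{-1}$. Define
$$
\mathcal E_k=\mathbb E\Big[(f(\zeta_1)^2+1)\prod_{j=2}^kf(\zeta_j)+\sum_{j=2}^k\sum_i\frac1{(\chi_i-\zeta_1)(\chi_i-\zeta_j)^2}\prod_{l\ne1,j}f(\zeta_l)\Big].
$$
We use the following special case of the bulk convergence criterion of Ref. [16].

**Theorem 5.1** (Bourgade and Huang). *Consider a sequence of such configurations for which $f(\zeta)$ has finite moments of all orders. Suppose that, for every $k\ge1$, $\mathcal E_k\to0$ locally uniformly in $\zeta_1,\dots,\zeta_k\in\mathbb C\setminus\mathbb R$. Then $\sum_i\delta_{\chi_i}$ converges in distribution, for the vague topology, to the ${\rm Sine}_2$ process of density $1/\pi$.*

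Take $\theta=\delta/2$. Let $u$ be uniform on $[0,\eta]$ and independent of $H$. Choose
$$
E=E_\varphi+u,\qquad \chi_i=N\sin\varphi\,(\lambda_i-E),\qquad f_0=-\cot\varphi .
$$

**Lemma 5.2.** *For fixed $k$ and $c>0$, we have $\mathcal E_k=O(M^{-1/3})$, uniformly in $\varphi$ and in $|{\rm Im}\,\zeta_j|\ge c$, $|\zeta_j|\le M$.*

*Proof.* Put $z^{(j)}=E+\zeta_j/(N\sin\varphi)$ and $R_j=R(z^{(j)})$. Then
$$
f(\zeta_j)=\frac{\langle R_j\rangle-\cos\varphi}{\sin\varphi}\prec1,\qquad \partial_\alpha R_j=-R_j\mathring A_\alpha R_j .
$$
Let $\tilde R=R_1-G$, $V_\alpha=\langle\mathring A_\alpha\tilde R\rangle$ and $\mathcal O=\prod_{j\ge2}f(\zeta_j)$. Gaussian integration by parts gives
$$
\mathbb E[(g\cdot V)\,\mathcal O]=\mathbb E[({\rm div}V)\,\mathcal O]+\mathbb E[V\cdot\nabla\mathcal O]. \tag{5.5}
$$
We write $\approx$ for equality up to an error whose modulus, averaged over $u$, is $\prec M^{-1/2}$.

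(i) *Remainders.* We have $\tilde R=\eta^{-1}vZv$, where $Z$ is a function of $H$ with $|Z|\le C\eta|R_1|$. Similarly, $R_j^2/N=\eta^{-1}vZ'v$ with $|Z'|\le C\eta|R_j|$. We claim that
$$
\tau(Z\mathcal T(Z))\approx0,\qquad M^{-1}{\rm tr}[T_+(Z\otimes Z')]\approx0 . \tag{5.6}
$$
Work in an eigenbasis of $H$, and apply the Cauchy–Schwarz inequality in one of the two indices. Each expression is then bounded by
$$
M^{-1}(\|Z\|_2+\|Z'\|_2)\sum_i|Z_{ii}|\,t_i ,
$$
where the $t_i$ do not depend on $u$ and $\sum t_i^2\le\|T_+\|_2^2$.

The prefactor is $\prec1$ by Eq. (5.3). Direct integration gives $\mathbb E_u|Z_{ii}|\lesssim(v^2)_{ii}$. Hence the $u$-average of the sum is $\lesssim\sqrt M\,\|T_+\|_2\prec M^{-1/2}$. This proves Eq. (5.6).

(ii) *The left side of Eq. (5.5).* By Eq. (2.5), $g\cdot\nabla\sigma={\rm Im}(z_*\langle G\rangle)/\rho=E_\varphi+O(\eta)$. Consequently
$$
g\cdot V=(z^{(1)}-g\cdot\nabla\sigma)\langle R_1\rangle-(z_*-g\cdot\nabla\sigma)\langle G\rangle\approx0 .
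$$

(iii) *The divergence.* Direct differentiation gives
$$
-{\rm div}V=\langle R_1\rangle^2-\langle G\rangle^2+\langle\tilde R\rangle\sum_\alpha\sigma_{\alpha\alpha}+2\langle\tilde R\,\mathcal D(G)\rangle+\tau(Z\mathcal T(Z)).
$$
Here $|\langle\tilde R\,\mathcal D(G)\rangle|\le C\mu_0\langle|R_1|\rangle\approx0$. Equations (2.5) and (5.1) give $\langle G\rangle\approx e^{i\varphi}$ and $\sum_\alpha\sigma_{\alpha\alpha}\approx-2\cos\varphi$. Therefore
$$
-{\rm div}V\approx\langle R_1\rangle^2-2\cos\varphi\,\langle R_1\rangle+1=\sin^2\!\varphi\,\big(f(\zeta_1)^2+1\big).
$$

(iv) *The gradient term.* By Eq. (5.6),
$$
-\sin\varphi\;V\cdot\nabla f(\zeta_j)=\sum_\alpha\langle\mathring A_\alpha\tilde R\rangle\langle\mathring A_\alpha R_j^2\rangle\approx N^{-2}\langle\tilde RR_j^2\rangle .
$$
Since $N^{-2}\langle GR_j^2\rangle\prec M^{-1}$, the right side is $\approx\sin^3\!\varphi\sum_i(\chi_i-\zeta_1)^{-1}(\chi_i-\zeta_j)^{-2}$.

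Substituting (ii)–(iv) into Eq. (5.5) proves the lemma. □

### 5.3. Proof of Theorem 1.3

Choose $\varphi$ independently of $H$ and $u$, so that $\mathsf F(-2\cos\varphi)$ is uniform on $J$. By Lemma 5.2 and Theorem 5.1, the points $\chi_i/\pi$ converge to the unit-density ${\rm Sine}_2$ process.

By Eqs. (5.1) and (5.2), w.o.p. the conditional law of $N\mathsf F(E)$ given $H$ is within $o(1)$, in total variation, of the uniform law on $J_N$. On bounded sets, $x_i-N\mathsf F(E)=(1+o(1))\chi_i/\pi$. Hence $\mathbb E\,\mathcal P_H$ converges to the ${\rm Sine}_2$ law.

The random measures $\mathcal P_H$ are therefore tight. A bounded shift of $x$ changes its law by $O(1/N)$ in total variation. So every subsequential limit is almost surely translation invariant, and its mean is the ${\rm Sine}_2$ law. That law is ergodic [19], hence extreme among translation-invariant laws. The limit must equal it almost surely. □

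### 5.4. Proof of Theorem 1.4

**(i) Uniform integrability.** We extract a moment bound from the loop equations, as in Ref. [20]. Let $\zeta=id$ with $1\le d\le M$, and put $P=f(\zeta)^2+1$. Apply Lemma 5.2 with $k=1$, and with $k=3$ and $\zeta_2=\zeta_3=\bar\zeta$. Adding the two results gives
$$
\mathbb E|P|^2\le2d^{-2}\,\mathbb E|f(\zeta)|^2+CM^{-1/3}\le2d^{-2}(1+\mathbb E|P|)+CM^{-1/3}.
$$
Since $|f+i|\ge1$, it follows that
$$
\mathbb E|f(id)-i|^2\le Cd^{-2}+CM^{-1/3}. \tag{5.7}
$$

Apply this with a slightly larger interval $J$, and change variables using Eq. (5.2). For $x$ uniform on $J_N$, the number of levels within a fixed distance of $x$ then has a bounded second moment.

Next combine Eq. (5.7) with Eq. (5.4), taken with $d'=8d$. The probability that no level lies within $d$ of $x$ is at most $Cd^{-2}+CM^{-1/3}$. Integrate this bound over $d$, recalling that bulk spacings are $\prec1$. For fixed $d\ge1$ we obtain
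$$
\limsup_{N\to\infty}\ \frac1{|J_N|}\,\mathbb E\sum_{x_j\in J_N}(s_j-2d)_+^2\le\frac Cd . \tag{5.8}
$$

**(ii) Autocovariances.** Let $\Phi$ be continuous and compactly supported on $[0,\infty)^{k+1}$. Let $\phi_0$ be a continuous, compactly supported probability density. Up to negligible boundary terms, the average
$$
\frac1{|J_N|}\sum_{x_j\in J_N}\Phi(s_j,\dots,s_{j+k})
$$
is the $\mathcal P_H$-expectation of $\sum_j\phi_0(x_j-x)\Phi(s_j,\dots,s_{j+k})$. By Theorem 1.3 and the second-moment bound, it converges in $L^1(\mathbb P)$ to the corresponding expectation for the stationary sequence of ${\rm Sine}_2$ spacings.

Equation (5.8) extends this convergence to functions of quadratic growth. Thus
$$
\frac1{|J_N|}\sum_{x_j\in J_N}(s_j-1)(s_{j+k}-1)\longrightarrow I_k\qquad\text{in }L^1(\mathbb P), \tag{5.9}
$$
where $I_k$ is the $k$-th autocovariance of the ${\rm Sine}_2$ spacings.

**(iii) Identification.** Riser, Tian and Kanzieper [21] showed that
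$$
I_k=\frac1\pi\int_0^\pi4\sin^2(\omega/2)\,S_\infty(\omega)\cos(k\omega)\,d\omega .
$$
Up to boundary terms, the left side of Eq. (5.9) is the corresponding Fourier coefficient of $S_H^{\rm sp}$. This proves the theorem for cosine polynomials. Since $S_H^{\rm sp}\ge0$ has bounded expected mass, uniform approximation gives it for all continuous $\phi$. □

## Appendix. Proof of Corollary 1.5

(i) Put $A_\alpha=P_\alpha/\sqrt m$. The maps $X\mapsto\sum A_\alpha XA_\alpha$ and $X\mapsto\sum A_\alpha XA_\alpha^T$ are diagonal in the orthogonal basis of Pauli strings. Their eigenvalues are the two averages in Eq. (1.2). The matrix of the second map is $\sum A_\alpha\otimes A_\alpha$. This proves (H1) and (H2). The link between small-bias sets and (H1) goes back to Ref. [22].

Let $X$ be a product of $l$ independent copies of $H$. A product of Pauli strings is a Pauli string up to a phase, so
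$$
\sum_\alpha A_\alpha XA_\alpha-\langle X\rangle=\sum_{\beta_1,\dots,\beta_l}g^{(1)}_{\beta_1}\cdots g^{(l)}_{\beta_l}Z_{\beta_1\dots\beta_l},\qquad \|Z_{\beta_1\dots\beta_l}\|\le N^{-\kappa}m^{-l/2}.
$$
Equation (2.1) implies $\mathbb E\|\sum\xi_iZ_i\|^2\le C\log N\sum\|Z_i\|^2$. Applying this $l$ times bounds the mean squared norm by $(C\log N)^lN^{-2\kappa}$. Hence (H3) holds with $\delta=\kappa/2$.

(ii) The sum of $\chi(P',P)$ over all $N^2$ strings $P'$ vanishes for $P\ne1$. The sum of $\epsilon(P')\chi(P',P)$ factorizes over the qubits and equals $\pm N$. So every summand in Eq. (1.2) has mean $O(1/N)$.

By Hoeffding's inequality and a union bound, the left side of Eq. (1.2) is w.o.p. at most $m^{-1/2}\log N+C/N$. Condition on the strings and apply (i). The exceptional event does not affect $L^1$ convergence, because $S_H^{\rm sp}\le CN$. □
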